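\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,bbm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,noitemsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^*}}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\N}{\mathbb N}
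\newcommand{\bu}{\mathbbm u}
\newcommand{\bv}{\mathbbm v}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\cont}{\mathrm c}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}

\begin{document}

\title[Classification of equivariantly $\Ot$- and $\Oi$-stable actions]{Classification of equivariantly $\Ot$-stable and $\Oi$-stable actions on separable \Cs-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a second-countable, locally compact group. We classify, up to cocycle conjugacy, all $G$-actions on separable, stable or unital \Cs-algebras that absorb the trivial action on $\Ot$. The algebras need not be nuclear or exact, and the actions need not be amenable or outer. The invariant of an action on $A$ is the ideal lattice of $(A\otimes_{\max}D)\rtimes G$, as a functor of an auxiliary $G$-algebra $D$. Actions that absorb the trivial action on $\Oi$ are classified by the associated ideal-related Kasparov theory. For the trivial group, this extends Kirchberg's classification theorems to non-nuclear \Cs-algebras. We compute the invariant in three situations and obtain an Ocneanu-type theorem for non-nuclear algebras, a classification of equivariantly $\Ot$-stable finite group actions on nuclear algebras by finitely many ideal lattices, and a classification of a large class of quasi-free actions of arbitrary groups on $\Oi$.
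\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\renewcommand\thetheorem{\Alph{theorem}}

The classification of group actions has accompanied that of operator algebras since Connes's work on injective factors. For von Neumann algebras it reaches well beyond outer actions on injective factors. It allows actions with inner parts, and Ocneanu's theorem on centrally free actions \cite{Ocn85} applies to McDuff factors that are not injective. The theory for purely infinite \Cs-algebras has been more restrictive. It rests on the Kirchberg--Phillips theorem \cite{Kir,Phi00} and its non-simple version, due to Kirchberg \cite{Kir00} and proved in full by Gabe \cite{Gab20,Gab24}. Separable, nuclear, stable \Cs-algebras are classified by their primitive ideal space if they absorb $\Ot$, and by ideal-related $KK$-theory if they absorb $\Oi$.

The dynamical counterpart of absorbing $\Ot$ or $\Oi$ is to absorb the trivial action on that algebra up to cocycle conjugacy. Such actions are called \emph{equivariantly $\Ot$-stable} or \emph{equivariantly $\Oi$-stable}. Following work of Izumi \cite{Izu04}, Szab\'o \cite{Sza18b}, Suzuki \cite{Suz21} and others, Gabe and Szab\'o \cite{GS24} classified amenable, isometrically shift-absorbing actions on Kirchberg algebras by equivariant $KK$-theory. Isometric shift-absorption is a strong form of outerness. Pagliero and Szab\'o \cite{PS} then showed that amenable, isometrically shift-absorbing, equivariantly $\Ot$-stable actions on separable, stable, nuclear \Cs-algebras are classified by the induced action on the primitive ideal space. Their theorem is the starting point of this article.

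These two theorems assume nuclearity of the algebra, amenability of the action, and outerness. We show that none of the three is needed for a classification by ideals. Their role is to make the following invariant small. Here $G$ is any second-countable, locally compact group.

\begin{definition}\label{def:A}
For separable $G$-\Cs-algebras $A$ and $D$, let
\[
A\boxtimes D=(A\otimes_{\max}D)\rtimes G
\]
be the full crossed product by the diagonal action, and let $\I_A(D)$ be its lattice of closed ideals. An equivariant $*$-homomorphism $\rho:D\to D'$ induces a map $\rho_*:\I_A(D)\to\I_A(D')$, which sends an ideal to the ideal generated by its image. We call $\I_A$ the \emph{ideal functor} of $A$.
\end{definition}

Our main result is the following (see Theorem \ref{thm:classification}).

\begin{theorem}\label{thm:B}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be equivariantly $\Ot$-stable actions on separable \Cs-algebras that are both stable or both unital. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if $\I_A$ and $\I_B$ are naturally isomorphic. Every natural isomorphism is induced by a cocycle conjugacy.
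\end{theorem}

Thus $\I_A$ is a complete invariant of $\alpha\otimes\id_{\Ot\otimes\K}$ for every action $\alpha$ on a separable \Cs-algebra. When $G$ is discrete, a single algebra $D$ suffices (Remark \ref{rem:single}). To our knowledge the result is new even for the trivial group, where it reads as follows.

\begin{corollary}\label{cor:C}
Let $\mathfrak U$ be the universal \Cs-algebra generated by a sequence of contractions. Separable \Cs-algebras $A$ and $B$ satisfy $A\otimes\Ot\otimes\K\cong B\otimes\Ot\otimes\K$ if and only if there is an isomorphism between the ideal lattices of $A\otimes_{\max}\mathfrak U$ and $B\otimes_{\max}\mathfrak U$ that commutes with the maps induced by the endomorphisms of $\mathfrak U$.
\end{corollary}

Given a natural isomorphism $\Phi:\I_A\to\I_B$, the equivariant Kasparov cycles that respect $\Phi$ form a group $KK^G_\Phi(A,B)$; see Definition \ref{def:KK}.

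\begin{theorem}\label{thm:D}
Two equivariantly $\Oi$-stable actions on separable, stable \Cs-algebras $A$ and $B$ are cocycle conjugate if and only if there is a natural isomorphism $\Phi:\I_A\to\I_B$ such that $KK^G_\Phi(A,B)$ contains an invertible element.
\end{theorem}

There is also a unital version. The cocycle conjugacy that we construct induces $\Phi$, but we do not prove that it represents the given $KK$-class.

The ideal functor is large in general, so it matters that it can be computed. We do this in three situations, one for each hypothesis that was removed. The first concerns non-nuclear algebras. Part (i) below also addresses the problem, raised in \cite{GS24}, of describing isometric shift-absorption in more familiar terms; for compact groups see \cite{Izu24,MS26}. Part (ii) is an analogue of Ocneanu's theorem, and for $G=\mathbb R$ it should be compared with \cite{Sza21b}.

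\begin{theorem}\label{thm:E}
Let $A$ be a separable \Cs-algebra.
\begin{enumerate}
\item An equivariantly $\Oi$-stable action on $A$ is amenable and isometrically shift-absorbing if and only if, for all $D$, every ideal of $A\boxtimes D$ comes from an invariant ideal of $A\otimes_{\max}D$.
\item Suppose that $A$ is stable or unital, and let $\alpha,\beta:G\curvearrowright A$ be amenable, isometrically shift-absorbing and equivariantly $\Ot$-stable. If $\alpha_g$ and $\beta_g$ are approximately unitarily equivalent for each $g\in G$, then $\alpha$ and $\beta$ are cocycle conjugate.
\end{enumerate}
\end{theorem}

The second concerns actions with no outerness property (see Theorem \ref{thm:finite}).

\begin{theorem}\label{thm:F}
If $G$ is finite and $A$ and $B$ are nuclear, then it suffices to use finite-dimensional $D$ in Theorem \ref{thm:B}. The invariant then consists of the ideal lattices of the twisted crossed products $A\rtimes_\omega H$, for $H\leq G$ and $[\omega]\in H^2(H,\mathbb T)$, and finitely many maps between them.
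\end{theorem}

The third concerns non-amenable actions. A unitary representation $\sigma$ on a separable, infinite-dimensional Hilbert space defines a quasi-free action $\gamma^\sigma:G\curvearrowright\Oi$. This action fixes the vacuum state, so it is not amenable unless $G$ is. All faithful quasi-free actions of a finite group \cite{GI11}, or of a discrete amenable group \cite{GS24}, are cocycle conjugate. For general groups a new invariant appears (see Theorem \ref{thm:quasifree}).

\begin{theorem}\label{thm:G}
Suppose that $\sigma$ and $\tau$ each have an orthonormal sequence of almost invariant vectors. Then $\gamma^\sigma$ and $\gamma^\tau$ are cocycle conjugate if and only if $\bigoplus_{n\geq0}\sigma^{\otimes n}$ and $\bigoplus_{n\geq0}\tau^{\otimes n}$ are weakly equivalent.
\end{theorem}

Let us describe the method and its sources. Kirchberg and R{\o}rdam observed that membership in a closed operator convex cone of completely positive maps can be tested on ideals of maximal tensor products \cite{KR05,Kir}; see also \cite{Gab22}. Proposition \ref{prop:separation} is an equivariant form of their separation theorem. The harder problem is to produce any completely positive maps from an abstract map of ideal lattices. The construction behind \cite{Gab20,PS} uses nuclearity, abelian subalgebras and Michael's selection theorem. Our main technical result replaces it (see Theorem \ref{thm:realization}).

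\begin{theorem}\label{thm:H}
For separable $G$-\Cs-algebras $A$ and $B$, every supremum-preserving natural transformation $\I_A\to\I_B$ is induced by an equivariant \Cs-correspondence from $A$ to $B$.
\end{theorem}

To prove this, we evaluate the transformation on the commutant of $B$ in a universal representation. This gives a correspondence with values in a von Neumann completion of $B$. Naturality implies a semicontinuity property, and the Krein--\v Smulian theorem then lets us descend to $B$. A second obstacle is that the passage from correspondences to $*$-homomorphisms in \cite{Gab20,GS24,PS} uses exactness. We use invertibility of the transformation instead, to produce a scaling element in the sense of Blackadar and Cuntz \cite{BC82}.

The other ingredients are adapted from earlier work. We compare morphisms through projections in a relative commutant, as in \cite{Gab20}. Weak containment, absorption and the treatment of operator homotopies by quasicentral approximate units follow \cite{GS25}. The conversion of $KK$-classes into morphisms is modelled on \cite{Kir,Gab24,GS24}, and the intertwining theorems are those of \cite{Sza21}. Kasparov theory with a restricted class of modules goes back to Skandalis \cite{Ska88} and Kirchberg \cite{Kir}; see \cite{Sza26} for a recent uniqueness theorem covering several such theories.

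Section 1 fixes notation. Section 2 studies the ideal functor and contains the proof of Theorem \ref{thm:H}. Sections 3 and 4 establish the uniqueness and existence theorems, which are combined in Section 5. The computations are carried out in Section 6.

\section{Preliminaries}
\renewcommand\thetheorem{\arabic{section}.\arabic{theorem}}

\begin{notation}
We fix a second-countable, locally compact group $G$ and a left Haar measure. A \emph{$G$-algebra} is a \Cs-algebra with a point-norm continuous $G$-action. The letters $A$ and $B$ denote separable $G$-algebras, with actions $\alpha$ and $\beta$, and $A^\dagger$ is the unitization of $A$. Crossed products are full and ideals are closed. The symbol $\cD$ stands for $\Ot$ or $\Oi$. The algebras $\cD$ and $\K$ carry the trivial action unless we say otherwise.

A \emph{density} is a function $0\leq k\in C_c(G)$ with integral one, and $k\to\delta$ means that its support shrinks to $1_G$. We write $k*x=\int k(g)\,g(x)\,dg$, where the integral is weak if necessary. If $G$ acts on a Banach space $X$ by isometries, then $X^\cont$ is the set of elements with norm-continuous orbit map. For a \Cs-algebra $C$ with a possibly discontinuous action, $C_{\infty,G}$ is the quotient of $\ell^\infty(\N,C)^\cont$ by the null sequences. A map $\eta:\N\to\N$ with $\eta(n)\to\infty$ induces the reindexing endomorphism $\eta^*$ of $C_{\infty,G}$.
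\end{notation}

\begin{definition}[see \cite{Sza21}]
A \emph{cocycle morphism} $(\f,\bu):A\to B$ consists of a $*$-homomorphism $\f:A\to B$ and a strictly continuous $\beta$-cocycle $\bu:G\to\mathcal U(\M(B))$ with $\Ad(\bu_g)\circ\beta_g\circ\f=\f\circ\alpha_g$. It is a \emph{cocycle conjugacy} if $\f$ is bijective. Nondegenerate cocycle morphisms $(\f,\bu)$ and $(\psi,\bv)$ are \emph{approximately unitarily equivalent} if there are unitaries $U_n\in\M(B)$ such that $\Ad(U_n)\circ\f\to\psi$ pointwise and $U_n\bu_g\beta_g(U_n)^*\to\bv_g$ strictly, locally uniformly in $g$.
\end{definition}

\begin{theorem}[{see \cite[Theorems C and 4.10]{Sza21}}]\label{thm:intertwining}
\leavevmode
\begin{enumerate}
\item If the two compositions of nondegenerate cocycle morphisms $A\to B$ and $B\to A$ are approximately unitarily equivalent to the identity maps, then both morphisms are approximately unitarily equivalent to cocycle conjugacies.
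\item Let $\psi:A\to B_{\infty,G}$ be an equivariant $*$-homomorphism. Suppose that every reindexation $\eta^*\circ\psi$ is conjugate to $\psi$ by a $G$-fixed unitary in $1+B_{\infty,G}$. Then there are a cocycle morphism $(\f,\bu):A\to B$ and a unitary $W\in1+B_{\infty,G}$ with $\f=\Ad(W)\circ\psi$ and $\bu_g=W\beta_g(W)^*$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:standard}
Two standard facts will be used repeatedly.
\begin{enumerate}
\item Let $S\subseteq\M(B)$ be separable. Then $B$ has an increasing approximate unit $(e_n)$ of positive contractions that is \emph{quasicentral} for $S$ and \emph{quasi-invariant}. That is, $[e_n,s]\to0$ for $s\in S$, and $\beta_g(e_n)-e_n\to0$ locally uniformly \cite[Lemma 1.4]{Kas88}.
\item Two full, properly infinite projections in a \Cs-algebra are Murray--von Neumann equivalent if they have the same $K_0$-class \cite{Cun81}. A projection whose corner contains $\cD$ unitally is properly infinite, and its class vanishes if $\cD=\Ot$.
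\end{enumerate}
\end{remark}

\begin{definition}
A \emph{correspondence} $E:A\to B$ is a countably generated Hilbert $B$-module with a compatible continuous $G$-action and an equivariant $*$-homomorphism $A\to\cL(E)$. It is \emph{nondegenerate} if $\overline{AE}=E$, and \emph{proper} if $A$ acts by compact operators. The \emph{coefficient} of $\xi\in E$ is
\[
c_\xi:A^\dagger\times G\to B,\qquad c_\xi(a,g)=\ip{\xi,a\,g\xi}.
\]
We write $E^\infty$ for the sum of countably many copies of $E$, and $g(T)=gTg^{-1}$ for operators between correspondences. We call $E$ \emph{$\cD$-stable} if there are unital $*$-homomorphisms $\iota_n:\cD\to\cL(E)^G$ with $[\iota_n(d),a]\to0$ for all $d\in\cD$ and $a\in A$.
\end{definition}

An $\Ot$-stable correspondence is $\Oi$-stable. Since $\cD\cong\cD^{\otimes\infty}$, every nondegenerate correspondence with domain $A_0\otimes\cD$ is $\cD$-stable. A cocycle morphism $(\f,\bu)$ makes $B$ into a proper correspondence via $a\cdot b=\f(a)b$ and $g\cdot b=\bu_g\beta_g(b)$. Composition of nondegenerate cocycle morphisms corresponds to the tensor product.

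\section{The ideal functor and correspondences}

\begin{notation}
We use $A\boxtimes D$ and $\I_A(D)$ as in Definition \ref{def:A}. For an equivariant $*$-homomorphism $\rho:D\to D'$, we also write $\rho$ for the induced map $A\boxtimes D\to A\boxtimes D'$, and $\rho^*$ for the preimage map on ideals. A \emph{morphism} $\Phi:\I_A\to\I_B$ is a family of maps $\I_A(D)\to\I_B(D)$, for separable $G$-algebras $D$, that preserve arbitrary suprema and commute with every $\rho_*$. Morphisms are ordered pointwise.

A nondegenerate representation $L$ of $B\boxtimes D$ consists of commuting nondegenerate representations of $B$ and $D$ and a unitary representation $U$ of $G$ that is covariant for both. For a correspondence $E:A\to B$, the space $E\otimes_BL$ carries a representation of $A\boxtimes D$, with $G$ acting diagonally. This is Rieffel induction along $(E\otimes_{\max}D)\rtimes G$. Hence there is a unique morphism $\I(E):\I_A\to\I_B$ with
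\begin{equation}\label{eq:adjoint}
\I(E)(J)\subseteq\ker L\iff J\subseteq\ker(E\otimes_BL).
\end{equation}
We write $E\prec E'$ if $\I(E)\leq\I(E')$, and $E\sim E'$ if $\I(E)=\I(E')$.
\end{notation}

It follows from \eqref{eq:adjoint} that $\I(E\otimes_BE')=\I(E')\circ\I(E)$, that direct sums go to suprema, and that $E\sim\overline{AE}$. In particular, equivariant Morita equivalences and cocycle conjugacies induce isomorphisms. If $C$ is simple and nuclear with the trivial action, we identify $\I_{A\otimes C}$ with $\I_A$ via $J\mapsto J\otimes C$.

\begin{lemma}\label{lem:limits}
Let $E,E':A\to B$ be correspondences. Suppose that, for all $\xi$ in a dense subset of $E$, there is a bounded sequence $\eta_n\in(E')^\infty$ with $c_{\eta_n}\to c_\xi$ pointwise on $A\times G$. Then $E\prec E'$.
\end{lemma}
\begin{proof}
The elements $a\,d\,u(k)$, where $a\in A$, $d\in D$ and $u(k)=\int k(g)u_g\,dg$ with $k\in C_c(G)$, are total in $A\boxtimes D$. For a vector $v$ in a representation $L$ of $B\boxtimes D$ we have
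\begin{equation}\label{eq:coefficient}
\ip{\xi\otimes v,\ a\,d\,u(k)(\xi\otimes v)}=\int k(g)\ip{v,c_\xi(a,g)\,d\,U_gv}\,dg.
\end{equation}
By dominated convergence, the vector functional of $\xi\otimes v$ is the weak$^*$ limit of those of $\eta_n\otimes v$. It therefore vanishes on $\ker(E'\otimes_BL)$. The vectors $\xi\otimes v$ are total, so this kernel is contained in $\ker(E\otimes_BL)$.
\end{proof}

For the converse we need two lemmas. The first replaces an upper bound for an operator by one with a prescribed norm and modulus of continuity.

\begin{lemma}\label{lem:regularize}
Let $D$ be a $G$-algebra, $x\in A\boxtimes D$ self-adjoint, and $\e>0$. There is $C>0$ such that the following holds for $h(t)=Ct/(C+t)$ and all densities $k$ supported close enough to $1_G$. In every covariant representation of $A\otimes_{\max}D$ and for every operator $n\geq0$,
\[
x\leq n\quad\Longrightarrow\quad x\leq\e+k*h(n).
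\]
Moreover, $0\leq h(n)\leq n$ and $\|h(n)\|\leq C$, the orbit maps of the operators $k*h(n)$ are equicontinuous for fixed $k$, and every vector $\Omega$ satisfies
\begin{equation}\label{eq:regularize}
\ip{\Omega,(k*h(n))\Omega}\leq\ip{\Omega,n\Omega}+2C\|\Omega\|\max_{g\in\operatorname{supp}k}\|U_g\Omega-\Omega\|.
\end{equation}
\end{lemma}
\begin{proof}
Choose $C>\|x\|$ with $\|h(x)-x\|\leq\e/2$. The function $h$ is operator monotone on $(-C,\infty)$, so $x\leq\e/2+h(n)$. Now average over a neighbourhood of $1_G$ on which $\|u_gxu_g^*-x\|\leq\e/2$. The remaining claims follow from $0\leq h(t)\leq\min(t,C)$ for $t\geq0$.
\end{proof}

The second lemma expresses a functional of coefficients as a vector functional on an algebra $A\boxtimes D$. For $f\in L^1(G,A)$ and $\xi\in E$ put $f\xi=\int f(g)\,g\xi\,dg$. With $(af)(s)=af(s)$ and $(gf)(s)=\alpha_g(f(g^{-1}s))$, one has $(af)\xi=a(f\xi)$ and $(gf)\xi=g(f\xi)$. Given a family $(f_i)$ in $C_c(G,A)$, we write
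\[
\Gamma^\xi=\big(\ip{f_i\xi,f_j\xi}\big)_{i,j}.
\]

\begin{lemma}\label{lem:test}
Let $f_1,\dots,f_m\in C_c(G,A)$, and let $G$ act on $D=C_0(G)\otimes(M_m\oplus M_m)$ by translation. There is a self-adjoint $x\in A\boxtimes D$ with the following property. To every pair $\phi^+,\phi^-$ of positive functionals on $M_m(B)$ one can assign a separable representation $L$ of $B\boxtimes D$ and a vector $\Omega\in L$ such that:
\begin{enumerate}
\item $\ip{\xi\otimes\Omega,x(\xi\otimes\Omega)}=(\phi^+-\phi^-)(\Gamma^\xi)$ for all correspondences $E:A\to B$ and all $\xi\in E$;
\item on bounded sets of pairs, the vectors $\Omega$ are bounded, their orbit maps are equicontinuous, and the vector functional of $\Omega$ on $B\boxtimes D$ depends weak$^*$-continuously on $(\phi^+,\phi^-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\phi^\pm(b)=\sum_{i,j}\ip{v_i^\pm,\pi^\pm(b_{ij})v_j^\pm}$ with nondegenerate representations $\pi^\pm$ of $B$ on separable spaces $L^\pm$. Let $L_0=(L^+)^m\oplus(L^-)^m$, with the diagonal representation $\pi$ of $B$, the obvious action of $M_m\oplus M_m$, and the vector $v=(v^+,v^-)$. Let $L=L^2(G,L_0)$ be the regular representation. Thus $b$ acts at $s\in G$ by $\pi(\beta_s^{-1}(b))$, the group acts by translation, and $D$ acts by multiplication.

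The map $\xi\otimes\zeta\mapsto(s\mapsto s^{-1}\xi\otimes\zeta(s))$ identifies $E\otimes_BL$ with $L^2(G,E\otimes_BL_0)$. Under the Stone--von Neumann isomorphism $A\boxtimes D\cong A\otimes\K(L^2(G))\otimes(M_m\oplus M_m)$, the representation on this space is the evident one. Put $\check f_i(s)=\Delta(s)^{-1}f_i(s^{-1})$, where $\Delta$ is the modular function, so that $f_i\xi=\int\check f_i(s)\,s^{-1}\xi\,ds$. Let $x_0$ be the integral operator with $M_m(A)$-valued kernel $(\check f_i(s)^*\check f_j(t))_{i,j}$, and put $x=x_0\oplus-x_0$. Take $\Omega=k_0\otimes v$, where $k_0\in C_c(G)$ equals one on the supports of all $\check f_i$. Then (i) holds by construction. The functional of $\Omega$ on $B\boxtimes D\cong\K(L^2(G))\otimes(M_m(B)\oplus M_m(B))$ is $\ip{k_0,\,\cdot\,k_0}\otimes(\phi^+\oplus\phi^-)$, which gives (ii).
\end{proof}

The next result shows that $\prec$ is weak containment in the sense of \cite{GS25}. For the trivial group it is due to Kirchberg and R{\o}rdam \cite{KR05,Kir}.

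\begin{proposition}\label{prop:separation}
Let $E\prec E'$ with $E$ nondegenerate. Let $\xi\in E$, let $S\subseteq A^\dagger$ and $K\subseteq G$ be compact, and let $\e>0$. Then there are $l\geq1$ and $\eta\in(E')^l$ with $\|c_\xi-c_\eta\|\leq\e$ on $S\times K$.
\end{proposition}
\begin{proof}
Assume $\|\xi\|\leq1$. We first show that, for any $f_1,\dots,f_m$, the matrix $\Gamma^\xi$ lies in the closure of the convex cone $\{\Gamma^\eta:\eta\in(E')^l,\ l\geq1\}$. Let $\phi=\phi^+-\phi^-$ be a hermitian functional that is nonpositive on this cone. By the Hahn--Banach theorem it suffices to prove $\phi(\Gamma^\xi)\leq0$.

Take $D,x,L,\Omega$ from Lemma \ref{lem:test}, and let $q$ be the projection onto $\overline{B\Omega}$. The vectors $\eta\otimes\Omega$ are dense in $E'\otimes_BqL$, so the compression of $x$ to this space is nonpositive. For $t>0$ it follows that $x\leq1\otimes n$ on $E'\otimes_BL$, where
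\[
n=t+(\|x\|+t^{-1}\|x\|^2)(1-q).
\]
Lemma \ref{lem:regularize} gives $x\leq1\otimes n'$ with $n'=t+k*h(n)$. The operators $1$, $n'$ and the image of $D$ generate a separable $G$-algebra $D'$ that commutes with $B$. The kernel of $A\boxtimes D'$ on $E'\otimes_BL$ is contained in its kernel on $E\otimes_BL$. Hence $z^*(n'-x)z\geq0$ on $E\otimes_BL$ for all $z\in A\boxtimes D'$, and so $x\leq1\otimes n'$ there. Thus $\phi(\Gamma^\xi)\leq\ip{\Omega,n'\Omega}$. Letting $k\to\delta$ in \eqref{eq:regularize} gives $\phi(\Gamma^\xi)\leq2t\|\Omega\|^2$, and the claim follows.

Now choose $f\in C_c(G,A)$ with $\|f\|_1\leq1$ such that $f(f\xi)$ is close to $\xi$. Choose a fine finite net $S_0$ in the compact set $\{a\,gf:a\in S,\ g\in K\}\subseteq L^1(G,A)$. Apply the claim to the family consisting of $f$ and the convolutions $f'*f$ for $f'\in S_0\cup\{f\}$. We obtain $\eta_0\in(E')^l$ with $\|f\eta_0\|\leq2$ such that $\ip{f(f\eta_0),f'(f\eta_0)}$ is close to $\ip{f(f\xi),f'(f\xi)}$ for all $f'\in S_0$. The bound on $\|f\eta_0\|$ extends this estimate to all $f'=a\,gf$. So $\eta=f(f\eta_0)$ has the required property.
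\end{proof}

\begin{theorem}\label{thm:realization}
For every morphism $\Phi:\I_A\to\I_B$ there is a nondegenerate correspondence $E:A\to B$ with $\I(E)=\Phi$.
\end{theorem}
\begin{proof}
We may replace $B$ by $B\otimes\K$. For $I\in\I_B(D)$ let $\Psi(I)$ be the largest ideal $J$ with $\Phi(J)\subseteq I$. Then $\Psi$ preserves intersections and commutes with the maps $\rho^*$. For a non-separable $G$-algebra $D$, the algebra $A\boxtimes D$ is the inductive limit of the algebras $A\boxtimes D'$ over the separable invariant subalgebras $D'\subseteq D$. Its ideals therefore correspond to families of ideals of the $A\boxtimes D'$ that are compatible with preimages. Hence $\Psi$ extends to all $G$-algebras and keeps both properties.

Let $(H,U)$ be a nondegenerate covariant representation of $B$ that contains every separable one as a direct summand. Put $M=B''$ and $N=(B')^\cont$. The $G$-algebra $N$ is weakly dense in $B'$, so $N'=M$. We regard $H$ as a representation of $B\boxtimes N$, and set
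\[
J=\Psi(\ker H),\qquad Q=(A\boxtimes N)/J.
\]
Every separable representation of an algebra $B\boxtimes D$ is the essential part of the pullback of $H$ along some $\rho:D\to N$. By \eqref{eq:adjoint}, it suffices to find $E$ with $\ker(E\otimes_BH)=J$.

Naturality enters through the following principle.
\begin{itemize}[leftmargin=2.2em]
\item[$(\ast)$] Let $D$ be a unital $G$-algebra, and let $\rho_\lambda,\rho:D\to N$ be equivariant $*$-homomorphisms with $\bigcap_\lambda\rho_\lambda^*(\ker H)\subseteq\rho^*(\ker H)$. Let $x\in A\boxtimes D$ and $d\in D$ be self-adjoint. If $\rho_\lambda(x)\leq\rho_\lambda(d)$ in $\M(Q)$ for all $\lambda$, then $\rho(x)\leq\rho(d)$ in $\M(Q)$.
\end{itemize}
Indeed, applying $\Psi$ gives $\bigcap_\lambda\rho_\lambda^*(J)\subseteq\rho^*(J)$. So $\rho(z^*(d-x)z)\geq0$ in $Q$ for all $z\in A\boxtimes D$, and we let $z$ run through an approximate unit.

\smallskip
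\emph{Step 1: a correspondence over $M$.}
Let $(H',U')$ be the universal representation of $Q$, and let $\cE$ be the space of bounded $N$-linear operators $H\to H'$. This is a Hilbert $M$-module with $\ip{\xi,\eta}=\xi^*\eta$. The algebra $A$ acts by composition, and $G$ acts by $g\xi=U'_g\xi U_g^*$. For $\Omega\in H$ and self-adjoint $x\in\M(Q)$ define
\[
p(x,\Omega)=\inf\{\ip{\Omega,n\Omega}:n\in N_+,\ x\leq n\text{ in }\M(Q)\}.
\]
We claim that, for $x\in Q$,
\begin{equation}\label{eq:duality}
p(x,\Omega)=\sup\{\ip{\xi\Omega,x\,\xi\Omega}:\xi\in\cE^\cont,\ \|\xi\|\leq1\}.
\end{equation}
If $x\leq n$, then $\ip{\xi\Omega,x\xi\Omega}\leq\|\xi n^{1/2}\Omega\|^2\leq\ip{\Omega,n\Omega}$. This proves one inequality. For the other, note that $p(\cdot,\Omega)$ is sublinear. Choose a linear functional $\chi\leq p(\cdot,\Omega)$ with $\chi(x)=p(x,\Omega)$. It is positive, because $p(\cdot,\Omega)$ vanishes on negative elements. Its restriction to $Q$ is the functional of a vector $\zeta\in H'$, and for $n\in N$ we have
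\[
\|n\zeta\|^2\leq\chi(n^*n)\leq\|n\Omega\|^2.
\]
So $n\Omega\mapsto n\zeta$, extended by zero on $(N\Omega)^\perp$, defines a contraction $\xi\in\cE$ with $\ip{\xi\Omega,x\xi\Omega}=p(x,\Omega)$. The contractions $k*\xi\in\cE^\cont$ converge strongly to $\xi$ as $k\to\delta$. This proves \eqref{eq:duality}.

\smallskip
\emph{Step 2: $Q$ acts faithfully on the closed span of $\cE^\cont H$.}
Let $x\in(A\boxtimes N)_+$ annihilate $\cE^\cont H$. Then $p(x,\Omega)=0$ for all $\Omega$. Since $M$ is properly infinite, a finite sum of vector functionals on $N$ is a vector functional. So there is a net $n_\lambda\in N_+$ with $x\leq n_\lambda$ in $\M(Q)$ and $\ip{\Omega,n_\lambda\Omega}\to0$ for all $\Omega$. Fix $\e>0$, and use Lemma \ref{lem:regularize} to obtain $x\leq d_\lambda:=\e+k*h(n_\lambda)$. The bounded net $h(n_\lambda)$ tends to zero $\sigma$-weakly. Hence so does the positive net $k*h(n_\lambda)$, and therefore $d_\lambda\to\e$ strongly.

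The constant nets and $d=(d_\lambda)$ generate a unital $G$-algebra $D\subseteq\prod_\lambda N$. Its evaluation maps $\rho_\lambda$ converge pointwise strongly to an equivariant $*$-homomorphism $\rho:D\to N$. So $(\ast)$ applies and gives $x\leq\rho(d)=\e$ in $\M(Q)$. As $\e$ was arbitrary, $x\in J$.

\smallskip
\emph{Step 3: semicontinuity.}
Let $D$ be separable and $x\in A\boxtimes D$ self-adjoint. A $*$-homomorphism $\rho:D\to N$, always assumed equivariant, and a vector $\Omega\in H$ define a positive functional $\omega$ on $B\boxtimes D$. This functional determines the normal functionals $\ip{\Omega,\,\cdot\,\rho(d)U_g\Omega}$ on $M$. By \eqref{eq:duality} and the computation \eqref{eq:coefficient}, the number $p(\rho(x),\Omega)$ thus depends only on $x$ and $\omega$. We denote it by $p(x,\omega)$.

Suppose that $\omega_i\to\omega$ weak$^*$, where the $\omega_i$ are given by pairs $(\rho_i,\Omega_i)$ such that the vectors $\Omega_i$ are bounded and have equicontinuous orbit maps. We claim that
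\begin{equation}\label{eq:lsc}
p(x,\omega)\leq\sup_i p(x,\omega_i).
\end{equation}
Let $t$ exceed the right-hand side. Apply Lemma \ref{lem:regularize} and \eqref{eq:regularize} with $\e$, $h$ and $k$ independent of $i$. This gives a positive element $d=(d_i)\in\ell^\infty(\N,N)^\cont$ with $\rho_i(x)\leq d_i$ in $\M(Q)$ and $\ip{\Omega_i,d_i\Omega_i}\leq t$. Let $\tilde D\subseteq\ell^\infty(\N,N)^\cont$ be the separable unital $G$-algebra generated by $d$ and the range of $\bar\rho=(\rho_i)_i$. The evaluation maps and the vectors $\Omega_i$ define functionals on $B\boxtimes\tilde D$. Let $\tilde\omega$ be a weak$^*$ cluster point of these, and realize its GNS representation inside $H$ by $\tilde\rho:\tilde D\to N$ and $\tilde\Omega\in H$.

The hypothesis of $(\ast)$ holds for the evaluation maps and $\tilde\rho$. Therefore $\tilde\rho(\bar\rho(x))\leq\tilde\rho(d)$. We also have $\tilde\omega(d^{1/2}zd^{1/2})\leq t$ for all positive contractions $z\in B\boxtimes\tilde D$, so $\ip{\tilde\Omega,\tilde\rho(d)\tilde\Omega}\leq t$. The pair $(\tilde\rho\circ\bar\rho,\tilde\Omega)$ defines $\omega$, and hence $p(x,\omega)\leq t$.

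\smallskip
\emph{Step 4: extending functionals from $B$ to $M^\cont$.}
Let $\pi$ be a nondegenerate representation of $B$ on a separable space $L_0$. The regular representation $L^2(G,L_0)$ is a summand of $H$, and $M$ acts on it by decomposable operators. An element $y\in M^\cont$ is the norm limit of the elements $k*y$, so it is given by a unique norm-continuous field of operators. Let $\tilde\pi(y)$ be the value of this field at $1_G$. Then $\tilde\pi$ is a representation of $M^\cont$ extending $\pi$, and $M^\cont$ acts on $L^2(G,L_0)$ by the regular representation induced from $\tilde\pi$.

For $\phi=\ip{v,\pi(\cdot)w}\in B^*$ put $\tilde\phi=\ip{v,\tilde\pi(\cdot)w}$. On $M^\cont$, this is the pointwise limit as $k\to\delta$ of the normal extensions of $\int k(s)\,\phi\circ\beta_s^{-1}\,ds$. Consequently $\phi\mapsto\tilde\phi$ is well defined, linear and equivariant. It also follows that $\tilde\phi$ is the normal extension of $\phi$ when $\phi=\ip{v,\,\cdot\,w}$ with $v,w\in H$. The formula $j(y)(\phi)=\tilde\phi(y)$ now defines an equivariant $*$-homomorphism $j:M^\cont\to B^{**}$.

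\smallskip
\emph{Step 5: descent to $B$.}
Fix a sequence $(f_i)$ in $C_c(G,A)$ that is dense in $L^1(G,A)$. Let $X$ be the space of hermitian $\N\times\N$ matrices over $B$, with the topology of entrywise norm convergence. It is a separable real Fr\'echet space. Its dual $X^*$ is the union over $m$ of the spaces of hermitian functionals on $M_m(B)$. Let $\mathcal W$ be the convex hull of the matrices $j(\Gamma^\xi)$ for contractions $\xi\in\cE^\cont$, and put
\[
P(\phi)=\sup_{\Gamma\in\mathcal W}\phi(\Gamma)\geq0\qquad(\phi\in X^*).
\]
Let $\phi=\phi^+-\phi^-$ be any decomposition into positive functionals on $M_m(B)$. Take $x$ and $\Omega$ from Lemma \ref{lem:test}, and let $\omega$ be the functional of $\Omega$. By Step 4, the computation in that lemma applies to the Hilbert $M^\cont$-module $\cE^\cont$. It gives $\phi(j(\Gamma^\xi))=\ip{\xi\Omega,x\xi\Omega}$. Thus $P(\phi)=p(x,\omega)$ by \eqref{eq:duality}.

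Now let $\phi_i\to\phi$ be a bounded, weak$^*$ convergent sequence of hermitian functionals on $M_m(B)$ with $P(\phi_i)\leq1$. After passing to a subsequence, the positive and negative parts converge. Lemma \ref{lem:test}(ii) and \eqref{eq:lsc} then give $P(\phi)\leq1$. The polar of a neighbourhood of zero in $X$ is a bounded, hence weak$^*$ metrizable, set of functionals on some $M_m(B)$. So the convex set $\{P\leq1\}$ meets every such polar in a closed set. By the Krein--\v Smulian theorem for Fr\'echet spaces \cite[IV.6.4]{Sch71}, it is weak$^*$ closed. Let
\[
\mathcal V=\{\Gamma\in X:\phi(\Gamma)\leq1\text{ whenever }P(\phi)\leq1\}.
\]
The bipolar theorem gives $P(\phi)=\sup_{\Gamma\in\mathcal V}\phi(\Gamma)$ for all $\phi$. Hence the convex sets $\mathcal V$ and $\mathcal W$ have the same closure in the entrywise weak$^*$ topology on matrices over $B^{**}$.

\smallskip
\emph{Step 6: the correspondence.}
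Each $\Gamma\in\mathcal W$ extends to a contractive, positive definite sesquilinear form on $L^1(G,A)$ such that
\[
\Gamma(af,f')=\Gamma(f,a^*f'),\qquad\Gamma(gf,gf')=\beta_g(\Gamma(f,f'))
\]
for $a\in A^\dagger$ and $g\in G$. Entrywise weak$^*$ convergence of such forms implies weak$^*$ convergence at every pair $(f,f')$. So each $\Gamma\in\mathcal V$ extends to a form with the same properties and with values in $B$. The Hausdorff completion $E_\Gamma$ of $L^1(G,A)\odot B$ with respect to this form is a nondegenerate correspondence $A\to B$. Let $E$ be the direct sum of the $E_\Gamma$ over a countable dense subset of $\mathcal V$.

For $\Gamma\in\mathcal V\cup\mathcal W$, $f\in C_c(G,A)$ and $v\in H$, consider the functional on $A\boxtimes N$ given by
\[
a\,n\,u(k)\longmapsto\int k(g)\ip{v,\Gamma(f,a\,gf)\,n\,U_gv}\,dg.
\]
For $\Gamma\in\mathcal V$ this is the vector functional of $f\otimes v\in E_\Gamma\otimes_BH$. For $\Gamma=j(\Gamma^\xi)$ it is that of $(f\xi)v\in H'$. In all cases its norm is at most $\|f\|_1^2\|v\|^2$. The integrands are equicontinuous in $g$, so the functional depends weak$^*$-continuously on $\Gamma$. By Step 5, a positive element of $A\boxtimes N$ annihilates $E\otimes_BH$ if and only if it annihilates all vectors $(f\xi)v$ with $\xi\in\cE^\cont$. These vectors have the same closed span as $\cE^\cont H$. Step 2 now gives $\ker(E\otimes_BH)=J$.
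\end{proof}

We close this section with the Kasparov groups that appear in Theorem \ref{thm:D}.

\begin{definition}[cf.\ \cite{Kas88,Ska88,Kir}]\label{def:KK}
A \emph{cycle} $(E^+,E^-,F)$ consists of correspondences $E^\pm:A\to B$ and an operator $F\in\cL(E^+,E^-)^\cont$ such that
\[
Fa-aF,\quad(F^*F-1)a,\quad(FF^*-1)a,\quad(g(F)-F)a
\]
are compact for all $a\in A$ and $g\in G$. It lies \emph{over} a morphism $\Phi:\I_A\to\I_B$ if $\I(E^\pm)\leq\Phi$. A \emph{homotopy} over $\Phi$ is a cycle from $A$ to $C([0,1],B)$ whose fibres all lie over $\Phi$. The homotopy classes of cycles over $\Phi$ form the group $KK^G_\Phi(A,B)$. A proper correspondence $P$ with $\I(P)\leq\Phi$ has the class $[P]=[P,0,0]$.
\end{definition}

The condition concerns only the modules and not the operator. The Kasparov product of two cycles is defined on the tensor product of their modules, where it is unique and associative up to operator homotopy \cite{Kas88,Ska84}. The usual homotopy from a cycle to its product with $[A]$ has fibres $E^\pm$ and $\overline{AE^\pm}$. Hence the Kasparov product restricts to an associative, unital, biadditive product
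\[
KK^G_\Phi(A,B)\times KK^G_{\Phi'}(B,C)\to KK^G_{\Phi'\circ\Phi}(A,C),
\]
and cycles and homotopies may be taken nondegenerate. If $\Phi$ is an isomorphism, an element of $KK^G_\Phi(A,B)$ is called \emph{invertible} if it has an inverse in $KK^G_{\Phi^{-1}}(B,A)$.

\section{Uniqueness results}

We compare correspondences by means of the following algebra of approximate intertwiners. In this section and the next, $(h_n)$ is a fixed quasi-invariant approximate unit of $A$.

\begin{definition}
Let $E:A\to B$ be nondegenerate. Let $\mathcal C(E)$ be the \Cs-algebra of all $x\in\cL(E)_{\infty,G}$ such that
\[
xa=ax,\qquad(g(x)-x)a=0\qquad(a\in A,\ g\in G).
\]
Let $\cQ(E)$ be its quotient by the ideal $\{x:xA=0\}$. Let $\cR(E)\subseteq\cQ(E)$ be the ideal given by the image of $\mathcal C(E)\cap\K(E)_{\infty,G}$.
\end{definition}

By equicontinuity, the second condition holds locally uniformly in $g$ on representing sequences. A direct summand $P$ of $E$ defines a projection $1_P\in\cQ(E)$, whose corner is $\cQ(P)$. If $P$ is proper, then $1_P$ is represented by $(h_n1_P)_n$ and lies in $\cR(E)$. If $P$ is $\cD$-stable, then $\cQ(P)$ contains $\cD$ unitally.

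\begin{lemma}\label{lem:sequences}
Let $E,E':A\to B$ be nondegenerate, and let $x\in\cR(E)$ be represented by a sequence $x_n\in\K(E)$.
\begin{enumerate}
\item The element $x$ has a $G$-fixed representative in $\K(E)_{\infty,G}$.
\item Suppose that $y_n\in\K(E,E')$ satisfy $y_n^*a\,g(y_n)-x_n^*a\,g(x_n)\to0$ for all $a\in A^\dagger$, locally uniformly in $g$. Then $(y_n)$ defines an element $y\in1_{E'}\cR(E\oplus E')1_E$ with $y^*y=x^*x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $(x_nh_{m(n)})_n$, where $m(n)\to\infty$ sufficiently slowly. For (ii), use the identities
\begin{equation}\label{eq:squares}
\begin{aligned}
|ay-ya|^2&=y^*a^*ay-(y^*ay)^*a-a^*(y^*ay)+a^*(y^*y)a,\\
|g(y)-y|^2&=g(y^*y)+y^*y-y^*g(y)-(y^*g(y))^*.
\end{aligned}
\end{equation}
They show that both expressions are asymptotically the same for $y_n$ as for $x_n$, locally uniformly in $g$. So $(y_n)$ inherits boundedness, equicontinuity and the relations defining $\mathcal C$.
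\end{proof}

\begin{lemma}\label{lem:domination}
Let $E\prec E'$ be nondegenerate, and let $E'$ be $\Oi$-stable.
\begin{enumerate}
\item In Proposition \ref{prop:separation} one can take $\eta\in E'$.
\item For $x\in\K(E)$, compact sets $S\subseteq A^\dagger$ and $K\subseteq G$, and $\e>0$, there is $y\in\K(E,E')$ with $\|y^*a\,g(y)-x^*a\,g(x)\|\leq\e$ for all $(a,g)\in S\times K$.
\item If $E'$ is proper, then $1_{E'}$ is full in $\cR(E\oplus E')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Replace $(\eta_1,\dots,\eta_l)$ by $\sum_is_i\eta_i$, where the $s_i\in\cL(E')^G$ are isometries with orthogonal ranges that almost commute with $S$.

(ii) The correspondences $\K(E)$ and $\K(E,E')$ from $A$ to $\K(E)$ arise from $E$ and $E'$ by tensoring with $\K(E,B)$. So $\K(E)\prec\K(E,E')$, and (i) applies to the vector $x$.

(iii) Let $x\in\cR(E)$. By (ii) and Lemma \ref{lem:sequences}(ii), we have $x^*x=y^*1_{E'}y$ for some $y$. Thus the ideal generated by $1_{E'}$ contains both diagonal corners.
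\end{proof}

The next lemma is an approximate form of the stable uniqueness theorem \cite{GS25}, in which we control the added summand.

\begin{lemma}\label{lem:stable}
Let $P,P':A\to B$ be proper and nondegenerate, with $[P]=[P']$ in $KK^G_\Phi(A,B)$. Then there is a nondegenerate correspondence $Z$ with $\I(Z)\leq\Phi$ that contains both $P$ and $P'$ as direct summands, and such that $[1_P]=[1_{P'}]$ in $K_0(\cR(Z))$.
\end{lemma}
\begin{proof}
Let $\cE$ be a nondegenerate homotopy from $P$ to $P'$. We recall the standard reduction to an operator homotopy, in order to see which modules occur; see \cite{Ska84}, \cite[Section 18.5]{Bla98} and \cite[Remarque 5.11]{BS89}. After adding degenerate cycles, the two endpoint evaluations $C[0,1]\to\mathbb C$ become operator homotopic on a graded Hilbert space $L$ with a unital representation of $C[0,1]$. Form the Kasparov product of $\cE$ with this operator homotopy. The product respects operator homotopies, and its value on a degenerate cycle may be chosen degenerate. We obtain a norm-continuous path of cycles $(Z^+,Z^-,F_t)$ on $\cE\otimes_{C[0,1]}L$, whose endpoints are the sums of $P$, respectively $P'$, with a degenerate cycle.

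The correspondences $Z^\pm$ are nondegenerate. Hence $F_0$ and $F_1$ are coisometries that commute with $A$ and $G$, with kernels $P$ and $P'$. The condition on the fibres of $\cE$ says that $\I(\cE^\pm)(J)\subseteq C[0,1]\otimes\Phi(J)$ for all $J$. Therefore $\I(Z^\pm)\leq\Phi$.

Let $Y=Z^+\oplus Z^-$. Let $C\subseteq\cL(Y)$ be the separable $G$-algebra generated by $\K(Y)$, $A$, the projections $1_{Z^\pm}$ and all $F_t$. A quasi-invariant approximate unit of $\K(Y)$ that is quasicentral for $C$ defines a fixed element $e\in C_{\infty,G}$ commuting with $C$. We get an equivariant $*$-homomorphism
\[
\Lambda:C[0,1]\otimes C\to C_{\infty,G},\qquad f\otimes T\mapsto f(1-e)T.
\]
If a path $T$ has compact values, then $\Lambda(T)=T(0)$. If $T(1)=0$, then $\Lambda(T)\in\K(Y)_{\infty,G}$. Let $w$ be the image of the path $(F_t)$. The first property shows that $w\in\mathcal C(Y)$, and that
\[
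w^*w=1_{Z^+}-1_P,\qquad ww^*=1_{Z^-}\qquad\text{in }\cQ(Y).
\]
The second shows that $w-F_1\in\cR(Y)$. Hence $F_1^*w\in1+\cR(Z^+)$ is a partial isometry from $1-1_P$ to $1-1_{P'}$, and we may take $Z=Z^+$.
\end{proof}

\begin{theorem}[Uniqueness]\label{thm:uniqueness}
Let $A=A_0\otimes\cD\otimes\K$. Let $(\f,\bu),(\psi,\bv):A\to B$ be nondegenerate cocycle morphisms that induce the same morphism $\Phi:\I_A\to\I_B$. If $\cD=\Oi$, assume also that they have the same class in $KK^G_\Phi(A,B)$. Then they are approximately unitarily equivalent.
\end{theorem}
\begin{proof}
The associated correspondences $P$ and $P'$ are proper and $\cD$-stable. Let $Z=P\oplus P'$ if $\cD=\Ot$, and let $Z$ be as in Lemma \ref{lem:stable} otherwise. The projections $1_P,1_{P'}\in\cR(Z)$ are full by Lemma \ref{lem:domination}(iii). They are properly infinite and have the same $K_0$-class, so they are equivalent. Lifting a partial isometry between them gives contractions $w_n\in\K(P,P')=B$ such that, for $a\in A$ and $b\in B$,
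\begin{gather*}
w_n\f(a)-\psi(a)w_n\to0,\qquad w_n^*w_nb\to b,\qquad w_nw_n^*b\to b,\\
(\bv_g\beta_g(w_n)\bu_g^*-w_n)b\to0\quad\text{locally uniformly in }g.
\end{gather*}
The algebra $B$ is stable, because $A$ is stable and $\f$ is nondegenerate. After a small perturbation we may thus assume that $w_n\in r_nBr_n$, where $r_n\in\M(B)$ are projections that converge strictly to $1$ and satisfy $r_n\precsim1-r_n$. The usual $2\times2$ dilation then gives unitaries $U_n\in\M(B)$ with $r_nU_nr_n=w_n$. Since $w_n^*w_nb\to b$, we have $(U_n-w_n)b\to0$ for all $b\in B$. It follows that
\[
\lim_nU_n\f(a)\bu_g\beta_g(U_n)^*=\lim_nw_n\f(a)\bu_g\beta_g(w_n)^*=\lim_nw_n\f(a)w_n^*\bv_g=\psi(a)\bv_g,
\]
locally uniformly in $g$. For $g=1_G$ this says $\Ad(U_n)\circ\f\to\psi$. Hence $\psi(a)U_n\bu_g\beta_g(U_n)^*\to\psi(a)\bv_g$ as well. As $\psi$ is nondegenerate and the cocycles are unitary, this gives the required strict convergence.
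\end{proof}

\section{Existence results}

Theorem \ref{thm:realization} provides maps from $A$ into a multiplier algebra. We want to cut such a map down by an approximately central projection. The following lemma is the source of this projection, and it is where invertibility takes the place of exactness.

\begin{lemma}\label{lem:compression}
Let $B=B_0\otimes\Ot$, and let $\kappa:A\to\M(B_0)\otimes1$ be a nondegenerate equivariant $*$-homomorphism. Suppose that the resulting correspondence ${}_\kappa B:A\to B$ induces an isomorphism $\I_A\to\I_B$. Let $e\in\cR({}_\kappa B)$ be represented by positive contractions $e_n\in B$ that converge strictly to $1$. Then for every $x\in\cR({}_\kappa B)$ there is $y\in\cR({}_\kappa B)$ with $y^*y=x^*x$ and $ey=y$.
\end{lemma}
\begin{proof}
We suppress $\kappa$ in formulas. By Theorem \ref{thm:realization}, the inverse isomorphism is induced by a nondegenerate correspondence $F:B\to A$. Then ${}_\kappa F\sim A$ as correspondences $A\to A$, and $F\otimes_AB\sim B$ as correspondences $B\to B$. Both ${}_\kappa F$ and $B$ are $\Ot$-stable.

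Choose increasing finite sets $S_m\subseteq A^\dagger$ that contain $1$ and have dense union. Choose increasing compact neighbourhoods $K_m$ of $1_G$ whose interiors cover $G$. By Lemma \ref{lem:domination}(i) and nondegeneracy of $F$, there are $\zeta_m\in F$ with $\|\zeta_m\|\leq2$ and positive contractions $b_m\in B$ such that
\[
\|c_{b_m\zeta_m}(a,g)-h_ma\,\alpha_g(h_m)\|\leq1/m\qquad\text{on }S_m\times K_m.
\]
Choose $m(n)\to\infty$ so slowly that $\|e_nb_{m(n)}-b_{m(n)}\|\to0$.

Let $(x_n)$ represent $x$, and write $m=m(n)$. The vector $\zeta_m\otimes x_n\in F\otimes_AB$ satisfies
\[
c_{\zeta_m\otimes x_n}\big(b_ma\beta_g(b_m),g\big)=x_n^*\,c_{b_m\zeta_m}(a,g)\,\beta_g(x_n).
\]
The elements $b_ma\beta_g(b_m)$ with $(a,g)\in S_m\times K_m$, together with $1$, form a compact set $T_m\subseteq B^\dagger$. Apply Lemma \ref{lem:domination}(i) to $F\otimes_AB\prec B$. We find $z_n\in B$ whose coefficient is within $1/n$ of that of $\zeta_m\otimes x_n$ on $T_m\times K_m$. In particular $(z_n)$ is bounded. Put $y_n=b_mz_n$. Then $e_ny_n-y_n\to0$, and
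\[
y_n^*a\beta_g(y_n)-(h_mx_n)^*a\beta_g(h_mx_n)\to0
\]
for all $a\in A^\dagger$, locally uniformly in $g$. The sequence $(h_{m(n)}x_n)$ also represents $x$, so Lemma \ref{lem:sequences}(ii) completes the proof.
\end{proof}

\begin{theorem}[Existence]\label{thm:existence}
Every isomorphism $\Phi:\I_A\to\I_B$ is induced by a proper, nondegenerate correspondence $A\to B\otimes\Ot$.
\end{theorem}
\begin{proof}
Let $E$ be a nondegenerate correspondence with $\I(E)=\Phi$. It is full. Otherwise $E\otimes_BL=0$ for some nonzero covariant representation $L$ of $B$, and \eqref{eq:adjoint} would give $\Phi(A\rtimes G)\neq B\rtimes G$. So $\K(E)$ is equivariantly Morita equivalent to $B$. After replacing $B$ by $\K(E)\otimes\Ot$, we are in the situation of Lemma \ref{lem:compression}, and we must find a proper correspondence $Y\sim{}_\kappa B$. Write $\cR=\cR({}_\kappa B)$ and $\cQ=\cQ({}_\kappa B)$.

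Let $e\in\cR$ be given by a quasi-invariant approximate unit in $B_0\otimes1$ that is quasicentral for $\kappa(A)$. A suitable subsequence of it defines a positive contraction $e'\in\cR$ with $e'e=e$. The generators $s_1,s_2$ of $1\otimes\Ot$ define elements of $\cQ$ that commute with $e$ and $e'$. By Lemma \ref{lem:compression}, there is $y\in\cR$ with $y^*y=e'^2$ and $ey=y$. Since $(1-e'^2)^{1/2}e=0$, the element
\[
v=s_1y+(1-e'^2)^{1/2}\in1+\cR
\]
is an isometry with $v^*s_2e=0$. Therefore $p=1-vv^*$ is a projection in $\cR$ such that
\begin{equation}\label{eq:p}
ps_2e=s_2e.
\end{equation}
By Lemma \ref{lem:compression}, the element $e$ is full in $\cR$, and so is $\eta^*(e)$ for each reindexation $\eta^*$. By \eqref{eq:p}, both $p$ and $\eta^*(p)$ are full. Every element of $\cR$ commutes with a unital copy of $\Ot$ in $\cQ$, obtained from a sufficiently central sequence of unital embeddings $\Ot\to1\otimes\Ot$. Remark \ref{rem:standard}(ii) now shows that $p$ and $\eta^*(p)$ are equivalent.

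By Lemma \ref{lem:sequences}(i), $\cR$ is a quotient of $(B_{\infty,G}\cap\kappa(A)')^G$. Lift $p$ to a positive contraction $\bar p$ in this algebra. Then $\psi(a)=\bar p\kappa(a)$ defines an equivariant $*$-homomorphism $A\to B_{\infty,G}$. Lift a partial isometry from $p$ to $\eta^*(p)$ to a contraction $w$ in the same algebra, and set
\[
R(w)=\begin{pmatrix}(1-w^*w)^{1/2}&-w^*\\ w&(1-ww^*)^{1/2}\end{pmatrix}.
\]
This is a fixed unitary in $1+M_2(B)_{\infty,G}$ that conjugates $\psi\oplus0$ to $0\oplus\eta^*\psi$. Likewise $R(\eta^*(\bar p))$ conjugates $\eta^*\psi\oplus0$ to $0\oplus\eta^*\psi$. So Theorem \ref{thm:intertwining}(ii) applies to $\psi\oplus0$. It yields a cocycle morphism $(\f,\bu):A\to M_2(B)$ and a unitary $W$ with
\[
\f(a)\bu_g=W(\psi(a)\oplus0)\beta_g(W)^*.
\]

Let $Y$ be $B^2$ with the proper correspondence structure given by $(\f,\bu)$. For $\xi\in Y$ and $a\in A$ we have $c_\xi(a,g)=\zeta^*\kappa(a)\beta_g(\zeta)$, where $\zeta\in B_{\infty,G}$ is $\bar p^{1/2}$ times the first entry of $W^*\xi$. Lemma \ref{lem:limits} gives $Y\prec{}_\kappa B$. Conversely, $e$ acts as a unit on $B$, so \eqref{eq:p} implies $\psi(a)s_2b=s_2\kappa(a)b$ for $b\in B$. Hence
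\[
b^*\kappa(a)\beta_g(b)=\zeta'^*\f(a)\bu_g\beta_g(\zeta'),\qquad\text{where }\zeta'=W(s_2b\oplus0).
\]
Lemma \ref{lem:limits} gives ${}_\kappa B\prec Y$. Thus $\overline{AY}$ is the required correspondence.
\end{proof}

To prescribe a $KK$-class we need a Weyl--von Neumann--Voiculescu lemma, of the kind proved in \cite{GS25}. Call $V\in\cL(E,E')^\cont$ an \emph{essential intertwiner} if $Va-aV$ and $g(V)-V$ are compact for all $a\in A$ and $g\in G$.

\begin{lemma}\label{lem:absorption}
Let $E\prec\Theta$ be nondegenerate, and let $\Theta$ be $\Oi$-stable. Then there is a unitary essential intertwiner $E\oplus\Theta^\infty\to\Theta^\infty$.
\end{lemma}
\begin{proof}
Choose increasing finite sets $S_n$ of contractions in $A$ with total union, and compact sets $K_n$ exhausting $G$ as before. Take square roots of the differences of a suitable quasicentral, quasi-invariant approximate unit. This gives positive $d_n\in\K(E^\infty)$, $n\geq1$, with $\sum_nd_n^2=1$ strictly and
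\[
\|[d_n,a]\|\leq2^{-n},\qquad\|g(d_n)-d_n\|\leq2^{-n}\qquad(a\in S_n,\ g\in K_n).
\]
By Lemma \ref{lem:domination}(ii) there are $y_n\in\K(E^\infty,\Theta)$ with $\|y_n^*b\,g(y_n)-d_nb\,g(d_n)\|\leq4^{-n}$ for $g\in K_n$ and $b\in\{1,a,a^*a\}$, $a\in S_n$. The column $V=(y_n)_n:E^\infty\to\Theta^\infty$ is adjointable, and $V^*V-1$ is compact with norm at most $1/3$. By \eqref{eq:squares}, the norms $\|ay_n-y_na\|$ and $\|g(y_n)-y_n\|$ are at most $3\cdot2^{-n}$ on $S_n$ and $K_n$. So $V$ is an essential intertwiner. Replacing it by $V|V|^{-1}$, we may assume that it is an isometry. With the shift $T:E\oplus E^\infty\to E^\infty$, the required unitary is
\[
(\xi,\theta)\mapsto(1-VV^*)\theta+VT(\xi,V^*\theta).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:KKexistence}
Let $B=B_0\otimes\Oi$, let $\Phi:\I_A\to\I_B$ be an isomorphism, and let $z\in KK^G_\Phi(A,B)$. Then there is a proper, nondegenerate correspondence $P:A\to B$ with $\I(P)=\Phi$ and $[P]=z$.
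\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:existence} to $B_0$, form the exterior tensor product with $\Ot$, and compose with a non-unital embedding $\Ot\otimes\Ot\to\Oi$. This gives a proper, nondegenerate $\Theta:A\to B$ with $\I(\Theta)=\Phi$, together with a unital copy of $\Ot$ in $\cL(\Theta)$ that commutes with $A$ and $G$. In particular $[\Theta]=0$. If $t_1,t_2,\dots$ are isometries with orthogonal ranges in this copy of $\Ot$, then $(\theta_n)\mapsto\sum_nt_n\theta_n$ identifies $\Theta^\infty$ with a closed submodule of $\Theta$ that is invariant under $A$ and $G$.

Represent $z$ by a nondegenerate cycle $(E^+,E^-,F)$ with $\|F\|\leq1$. Kasparov's technical theorem \cite[Theorem 1.4]{Kas88} provides a positive contraction $T\in\cL(E^-)^\cont$ such that $(1-T)a$, $g(T)-T$ and $T(g(F)-F)$ are compact for all $a$ and $g$. As in \cite{Tho98}, we replace $F$ by $TF$ and may then assume that $g(F)-F$ is compact. Let $E_0^\pm$ be $E^\pm$ with the zero action of $A$. The dilation
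\[
\begin{pmatrix}F&-(1-FF^*)^{1/2}\\(1-F^*F)^{1/2}&F^*\end{pmatrix}:E^+\oplus E_0^-\to E^-\oplus E_0^+
\]
is a unitary essential intertwiner, and it also represents $z$. Add the identity on $\Theta^\infty$. By Lemma \ref{lem:absorption} applied to $E^-$, we can transport both sides to $Y=E_0^+\oplus\Theta^\infty$ along unitary essential intertwiners. Thus $z=[Y^+,Y^-,1]$, where $Y^\pm$ is the Hilbert module $Y$ with the actions of $A$ and $G$ changed to
\begin{equation}\label{eq:perturbed}
a+k^\pm(a)\quad\text{and}\quad\bu_g^\pm\,g,\qquad\text{with }k^\pm(a),\ \bu_g^\pm-1\in\K(Y).
\end{equation}
Here $\bu^\pm$ is norm-continuous.

Now $Y$ is an invariant submodule of the proper correspondence $\hat Y=E_0^+\oplus\Theta$. The inclusion $\K(Y)\subseteq\K(\hat Y)$ is equivariant and respects multiplication by $A$. So \eqref{eq:perturbed} also defines two proper correspondences $\hat Y^\pm$ on the module $\hat Y$. For a representation $L$ of $B\boxtimes D$, the representation $\hat Y^\pm\otimes_BL$ is the direct sum of $Y^\pm\otimes_BL$ and its orthogonal complement. The complement is annihilated by $\K(Y)$, so it is a subrepresentation of $\hat Y\otimes_BL$. Hence $\I(\hat Y^\pm)\leq\Phi$.

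The module $\{\xi\in C([0,1],\hat Y):\xi(0)\in Y\}$, with the two structures \eqref{eq:perturbed} and the operator $1$, is a homotopy over $\Phi$. It shows that
\[
z=[\hat Y^+,\hat Y^-,1]=[\hat Y^+]-[\hat Y^-].
\]
Let $\nu$ be an endomorphism of $\Oi$ with class $-1$ in $KK(\Oi,\Oi)=\mathbb Z$. Tensoring cycles and homotopies for $(\Oi,\Oi)$ with $B_0$ gives cycles and homotopies over the identity. So $\id_{B_0}\otimes\nu$ has class $-1$ in $KK^G_{\id}(B,B)$. We take $P$ to be the nondegenerate part of $\hat Y^+\oplus(\hat Y^-\otimes_{\id\otimes\nu}B)\oplus\Theta$.
\end{proof}

\section{The classification theorem}

A cocycle conjugacy induces an isomorphism $\Phi$ of ideal functors and an invertible element of $KK^G_\Phi$. Theorems \ref{thm:B} and \ref{thm:D} therefore follow from the next result.

\begin{theorem}[Classification]\label{thm:classification}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be actions on separable \Cs-algebras that are both stable or both unital. Let $\Phi:\I_A\to\I_B$ be an isomorphism. Assume one of the following.
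\begin{enumerate}
\item Both actions are equivariantly $\Ot$-stable.
\item Both actions are equivariantly $\Oi$-stable, and there is an invertible element $z\in KK^G_\Phi(A,B)$. In the unital case, the induced map $K_0(A)\to K_0(B)$ sends $[1_A]$ to $[1_B]$.
\end{enumerate}
Then $\Phi$ is induced by a cocycle conjugacy $(A,\alpha)\to(B,\beta)$.
\end{theorem}
\begin{proof}
Let $\cD=\Ot$ in case (i) and $\cD=\Oi$ in case (ii). Suppose first that $A$ and $B$ are stable. An action on a stable algebra is cocycle conjugate to its tensor product with $\id_\K$ \cite[Proposition 1.4]{GS24}. So we may assume that $A=A_0\otimes\cD\otimes\K$ and $B=B_0\otimes\cD\otimes\K$.

By Theorem \ref{thm:existence} or \ref{thm:KKexistence}, there is a proper, nondegenerate $P:A\to B$ with $\I(P)=\Phi$, and with $[P]=z$ in case (ii). As in the proof of Theorem \ref{thm:existence}, it is full. The nondegenerate action of $\K$ shows that $P\cong P^\infty$ as a Hilbert module. Hence $P\cong B^\infty\cong B$ as a Hilbert module \cite[Proposition 7.4]{Lan95}. This means that $P$ comes from a nondegenerate cocycle morphism $A\to B$. In the same way, $\Phi^{-1}$ and $z^{-1}$ give a nondegenerate cocycle morphism $B\to A$.

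By Theorem \ref{thm:uniqueness}, both compositions are approximately unitarily equivalent to the identity. By Theorem \ref{thm:intertwining}(i), the first morphism is approximately unitarily equivalent to a cocycle conjugacy. This conjugacy induces $\Phi$ by Lemma \ref{lem:limits}. In case (ii) it induces the same map on $K_0$ as $z$.

If $A$ and $B$ are unital, the stable case gives a cocycle conjugacy $(\f,\bu):A\otimes\K\to B\otimes\K$ that induces $\Phi$. The projections $\f(1\otimes e_{11})$ and $1\otimes e_{11}$ are full and properly infinite, and they have the same $K_0$-class. Choose $v\in B\otimes\K$ with $v^*v=1\otimes e_{11}$ and $vv^*=\f(1\otimes e_{11})$. Then $a\mapsto v^*\f(a\otimes e_{11})v$ and $g\mapsto v^*\bu_g(\beta_g\otimes\id)(v)$ form the required cocycle conjugacy.
\end{proof}

\begin{remark}\label{rem:single}
Let $G$ be discrete. Let $\mathfrak U$ be the universal (non-unital) \Cs-algebra generated by contractions $x_{n,g}$ for $n\in\N$ and $g\in G$, with $G$ translating the second index. Every separable $G$-algebra is a quotient of $\mathfrak U$, and equivariant $*$-homomorphisms from $\mathfrak U$ lift along equivariant surjections.

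Let $\Phi:\I_A(\mathfrak U)\to\I_B(\mathfrak U)$ be a lattice isomorphism that commutes with $\rho_*$ for all equivariant endomorphisms $\rho$. Given an equivariant surjection $q:\mathfrak U\to D$, choose $\rho$ with range $\ker q$. The kernel of $A\boxtimes\mathfrak U\to A\boxtimes D$ is $\rho_*(A\boxtimes\mathfrak U)$, and similarly for $B$. So $\Phi$ matches the two kernels, and there is a unique isomorphism $\Phi_D:\I_A(D)\to\I_B(D)$ with $\Phi_D\circ q_*=q_*\circ\Phi$. By the lifting property, $\Phi_D$ is independent of $q$ and natural in $D$. Thus $\Phi$ extends to an isomorphism of ideal functors. For the trivial group this proves Corollary \ref{cor:C}.
\end{remark}

\section{Computing the invariant}

\subsection*{Amenable, isometrically shift-absorbing actions}
Let $L^2(G,A)=L^2(G)\otimes A$, viewed as a correspondence $A\to A$ with $G$-action $\lambda\otimes\alpha$. By \cite{OS21}, $\alpha$ is \emph{amenable} precisely when there are contractions $\zeta_n\in L^2(G,A)$ such that
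\[
\ip{\zeta_n,\zeta_n}a\to a,\qquad a\zeta_n-\zeta_na\to0,\qquad(g\zeta_n-\zeta_n)a\to0
\]
for all $a\in A$, locally uniformly in $g$. It is \emph{isometrically shift-absorbing} \cite{GS24} if there is an equivariant linear map
\[
\mathfrak s:L^2(G)\to(A_{\infty,G}\cap A')/(A_{\infty,G}\cap A^\perp)\quad\text{with}\quad\mathfrak s(\xi)^*\mathfrak s(\eta)=\ip{\xi,\eta}1.
\]
Both properties are invariant under cocycle conjugacy.

\begin{theorem}\label{thm:isa}
For an equivariantly $\Oi$-stable action $\alpha$ on a separable \Cs-algebra $A$, the following are equivalent.
\begin{enumerate}
\item $\alpha$ is amenable and isometrically shift-absorbing.
\item $L^2(G,A)\sim A$.
\item For every separable $G$-algebra $D$, each ideal of $A\boxtimes D$ has the form $I\rtimes G$ for an invariant ideal $I\subseteq A\otimes_{\max}D$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii). For $b\in A$, the coefficients of $\zeta_nb$ converge to that of $b$. Moreover, the map $\sum_i\xi_i\otimes b_i\mapsto\sum_i\mathfrak s(\xi_i)b_i\in A_{\infty,G}$ preserves coefficients. Now apply Lemma \ref{lem:limits} twice.

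(ii)$\Rightarrow$(i). We may assume $A=A_0\otimes\Oi$. Put $E=L^2(G,A)$. Lemmas \ref{lem:domination}(ii) and \ref{lem:sequences}(ii), applied to $1_A\in\cR(A)$, give an element $y\in1_E\cR(A\oplus E)1_A$ with $y^*y=1_A$. A representing sequence of contractions in $\K(A,E)=E$ witnesses amenability.

Next apply the same lemmas to the element $e\in\cR(E)$ given by a quasicentral, quasi-invariant approximate unit of $\K(E)$. We obtain $y_n\in\K(E,A)$ with $y^*y=e^2$. Let $\mathfrak s(\xi)$ be the class of $(y_n(\xi\otimes h_n))_n$. For $a\in A$, both $\mathfrak s(\xi)a$ and $a\mathfrak s(\xi)$ are represented by $(y_n(\xi\otimes a))_n$. Hence $a^*\mathfrak s(\xi)^*\mathfrak s(\eta)b=\ip{\xi,\eta}a^*b$ and $\alpha_g(\mathfrak s(\xi))a=\mathfrak s(\lambda_g\xi)a$ for all $a,b\in A$, as required.

(ii)$\Leftrightarrow$(iii). Let $L$ be a representation of $A\boxtimes D$, and let $I$ be the kernel of its restriction to $A\otimes_{\max}D$. Then $L^2(G,A)\otimes_AL$ is the regular representation induced from this restriction. Its kernel depends only on $I$, and its restriction again has kernel $I$. So (ii) holds exactly when $\ker L$ is always determined by $I$. This is equivalent to (iii), because $I\rtimes G$ is one of the ideals that give rise to $I$.
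\end{proof}

\begin{corollary}\label{cor:ocneanu}
Let $\alpha$ and $\beta$ be amenable, isometrically shift-absorbing, equivariantly $\Ot$-stable actions on a separable, stable or unital \Cs-algebra $A$. If $\alpha_g$ is approximately unitarily equivalent to $\beta_g$ for each $g\in G$, then $\alpha$ and $\beta$ are cocycle conjugate.
\end{corollary}
\begin{proof}
The two diagonal actions on $A\otimes_{\max}D$ have the same invariant ideals. By Theorem \ref{thm:isa}, the two ideal functors are isomorphic, and Theorem \ref{thm:classification} applies.
\end{proof}

This completes the proof of Theorem \ref{thm:E}.

\begin{remark}
If $A$ is nuclear, then $\Prim(A\otimes D)=\Prim(A)\times\Prim(D)$ \cite{BK04}. Every ideal of $A\otimes D$ is then a supremum of ideals $I\otimes I'$, and $\rho_*(I\otimes I')=I\otimes\rho_*(I')$. For the actions considered in \cite{PS}, Theorem \ref{thm:isa} therefore shows that an equivariant homeomorphism $\Prim(A)\to\Prim(B)$ induces an isomorphism $\I_A\to\I_B$. So Theorem \ref{thm:B} recovers their classification up to cocycle conjugacy. For amenable, isometrically shift-absorbing actions on Kirchberg algebras, every cycle lies over the canonical isomorphism $\Phi$. Then $KK^G_\Phi=KK^G$, which is the invariant of \cite{GS24}. For nuclear algebras and the trivial group, $KK_\Phi$ is Kirchberg's ideal-related $KK$-theory.
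\end{remark}

\subsection*{Finite groups}
Since $A\boxtimes D\cong D\boxtimes A$, a correspondence $Z:D\to D'$ induces a map $Z_*:\I_A(D)\to\I_A(D')$.

\begin{theorem}\label{thm:finite}
Let $G$ be finite, and let $A$ and $B$ be nuclear. Every natural isomorphism $\Phi$ between the restrictions of $\I_A$ and $\I_B$ to finite-dimensional $G$-algebras extends to an isomorphism $\I_A\to\I_B$.
\end{theorem}
\begin{proof}
Let $D$ be a separable $G$-algebra and $\pi$ an irreducible representation of $D$. Let $D_\pi\subseteq D^{**}$ be the direct sum of the algebras of compact operators belonging to the inequivalent translates of $\pi$. Choose a full, invariant, finite-rank projection $q\in D_\pi$. Then $F_\pi=qD_\pi q$ is a finite-dimensional $G$-algebra, and $Z_\pi=D_\pi q$ is a correspondence $D\to F_\pi$.

\smallskip
\emph{Step 1: an ideal $J\in\I_A(D)$ is determined by the ideals $(Z_\pi)_*J$.}
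Put $C=A\otimes D$, and let $\mathfrak p$ be a primitive ideal of $C\rtimes G$. Then $\mathfrak p\cap C$ is the intersection of the translates of a primitive ideal of $C$. By nuclearity, the latter is the kernel of $\pi'\otimes\pi$ for irreducible representations $\pi'$ of $A$ and $\pi$ of $D$. The regular representation induced from $\pi'\otimes\pi$ has kernel $(\mathfrak p\cap C)\rtimes G$, and it is a finite sum of irreducible representations. One of these, say $T$, satisfies $\ker T\subseteq\mathfrak p$, and then $\ker T\cap C=\mathfrak p\cap C$.

In a crossed product by a finite group, two comparable prime ideals that have the same intersection with the coefficient ring are equal \cite[Theorem 1.2]{LP79}. Applied in $C^\dagger\rtimes G$, this gives $\ker T=\mathfrak p$. The restriction of $T$ to $D$ is a sum of translates of $\pi$, so $T$ extends to a nondegenerate representation of $A\boxtimes D_\pi$. Hence $T\cong Z_\pi\otimes_{F_\pi}T_0$ for a representation $T_0$ of $A\boxtimes F_\pi$. Thus $J\subseteq\mathfrak p$ if and only if $(Z_\pi)_*J\subseteq\ker T_0$.

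\smallskip
\emph{Step 2: $J$ is the supremum of the ideals $E_*I$ that it contains}, where $F$ is finite-dimensional, $I\in\I_A(F)$, and $E:F\to D$ is a correspondence.
Let $J_0$ be this supremum. Fix $\pi$, and write $F=F_\pi$ and $Z=Z_\pi$. By Step 1 it suffices to show that $Z_*J\subseteq Z_*J_0$.

Let $L=L^2(F,\operatorname{Tr})$, with $F$ acting by left multiplication, and let $R$ be the commutant of $F$ in $\cL(L)$. Add up the vectors $d^{-1/2}\sum_{i,j}e_{ij}\otimes e_{ji}$ over the blocks $M_d$ of $F$. The result is an invariant, $F$-central vector in $L\otimes F\subseteq L\otimes Z$ with inner product $1$. It defines an equivariant isometric $F$-bimodule map $v:F\to L\otimes Z$. The range projection $r=vv^*$ is an invariant finite-rank projection in $R\otimes D_\pi$.

Put $D'=\cL(L)\otimes D$, so that $F\subseteq\M(D')$. Let $J'\in\I_A(D')$ correspond to $J$ under Morita equivalence. The equivariant completely positive map $\theta=v^*(\cdot)v:D'\to F$ satisfies $rdr=\theta(d)r$, and it extends to a map $A\boxtimes D'\to A\boxtimes F$. The vector $v(1)$ generates $L\otimes Z$ as a $D'$-$F$-bimodule. Hence $\theta(J')$ generates $Z_*J$.

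By Kadison's transitivity theorem and separability, $r$ is the spectral projection at $1$ of a positive contraction $b\in R\otimes D$; cf.\ \cite{AAP86}. After averaging, $b$ is invariant. Let $b_n=f_n(b)$, where the continuous functions $0\leq f_n\leq1$ are supported in $[1-2^{-n},1]$ and satisfy $f_n(1)=1$ and $f_nf_{n+1}=f_{n+1}$. A state with value $1$ on $b$ is supported on $r$. By weak$^*$ compactness, it follows that $b_n(d-\theta(d))b_n\to0$ for $d\in D'$. The same then holds for all elements of $A\boxtimes D'$.

The $b_n$ commute with $A\boxtimes F$, so $I_n=\{y\in A\boxtimes F:yb_n\in J'\}$ is an ideal. Let $y\in\theta(J'_+)$ and $\e>0$. For large $n$ the distance from $yb_n^2$ to $J'$ is less than $\e$, and hence $(y-\e)_+\in I_{n+1}$. This shows that $Z_*J\subseteq\sup_nI_n$. The correspondence $E_n=\overline{b_n(L\otimes D)}:F\to D$ satisfies $(E_n)_*I_n\subseteq J$. Also $E_n\otimes_DZ$ contains $v(F)\cong F$. Therefore $I_n\subseteq Z_*(E_n)_*I_n\subseteq Z_*J_0$, which completes Step 2.

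\smallskip
\emph{Step 3: the extension.}
The map $\Phi$ commutes with $Z_*$ for every correspondence $Z:F\to F'$ between finite-dimensional $G$-algebras. Indeed, by taking suprema we may assume that $Z$ is finite-dimensional. Then $Z_*$ is the map induced by $F\to\K(Z\oplus F')$, followed by the inverse of the map induced by $F'\to\K(Z\oplus F')$.

With $E$ and $I$ as in Step 2, define $\Phi_D(J)=\sup\{E_*\Phi(I):E_*I\subseteq J\}$. For any correspondence $Z$ from $D$ to a finite-dimensional $G$-algebra, Step 2 gives
\[
Z_*\Phi_D(J)=\sup\Phi\big((E\otimes_DZ)_*I\big)=\Phi(Z_*J).
\]
By Step 1 this identity characterizes $\Phi_D(J)$. It follows that $\Phi_D$ is natural in $D$, and that the same construction applied to $\Phi^{-1}$ gives its inverse.
\end{proof}

Every finite-dimensional $G$-algebra is a direct sum of algebras induced from the adjoint action of a projective representation of a subgroup $H$. For such a summand $F$, the algebra $A\boxtimes F$ is Morita equivalent to a twisted crossed product $A\rtimes_\omega H$. There are finitely many summands up to equivariant Morita equivalence, and finitely many irreducible correspondences between any two of them. This proves Theorem \ref{thm:F}.

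\subsection*{Quasi-free actions}
The group $G$ is again arbitrary. Let $\sigma$ be a unitary representation on a separable, infinite-dimensional Hilbert space $\mathcal H$. Let $O_\sigma\cong\Oi$ be generated by a linear family $s(\xi)$, $\xi\in\mathcal H$, with $s(\xi)^*s(\eta)=\ip{\xi,\eta}1$. The quasi-free action is given by $\gamma^\sigma_g(s(\xi))=s(\sigma_g\xi)$. Put $\cF(\sigma)=\bigoplus_{n\geq0}\sigma^{\otimes n}$. Unitary representations are correspondences $\mathbb C\to\mathbb C$. For them, $\prec$ is the usual weak containment, by Lemma \ref{lem:limits} and Proposition \ref{prop:separation}.

\begin{theorem}\label{thm:quasifree}
Suppose that $\sigma$ has an orthonormal sequence $(v_n)$ with $\sigma_gv_n-v_n\to0$ locally uniformly, and that the same holds for $\tau$. Then $\gamma^\sigma$ and $\gamma^\tau$ are cocycle conjugate if and only if $\cF(\sigma)\sim\cF(\tau)$.
\end{theorem}
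\begin{proof}
Write $O=O_\sigma$. The Fock representation is a correspondence $X_\sigma:O\to\mathbb C$, and the unit map is a correspondence $\iota_\sigma:\mathbb C\to O$. We have $\iota_\sigma\otimes X_\sigma=\cF(\sigma)$. Put $R=X_\sigma\otimes\iota_\sigma$. For a vector $\mu$ in the algebraic Fock space, let $s(\mu)\in O$ be the associated creation operator.

\smallskip
\emph{Step 1: $R\sim O$, and $\gamma^\sigma$ is equivariantly $\Oi$-stable.}
Let $\omega$ be the vacuum state. One checks on monomials that $s(v_{n+i})^*a\,s(v_{n+j})\to\delta_{ij}\omega(a)$ as $n\to\infty$, for all $a\in O$. Consider the maps from the algebraic part of $R^l$ to $O$ that send $\mu\otimes b$ in the $i$-th summand to $s(\mu)s(v_{n+i})b$. They asymptotically preserve the functions $\ip{\xi,a\,g\xi'}$, locally uniformly in $g$. In particular $R\prec O$.

Conversely, let $L$ be a representation of $O\boxtimes D$. The isometry $\mathcal H\otimes L\to L$, $\xi\otimes\zeta\mapsto s(\xi)\zeta$, intertwines the actions of $D$ and $G$. Its Wold decomposition is $L=(X_\sigma\otimes L_0)\oplus L_1$, where $L_0$ is the complement of its range and $\mathcal H\otimes L_1\to L_1$ is unitary. The first summand is contained in $R\otimes_OL=X_\sigma\otimes L$. The map $\mu\otimes\zeta\mapsto\delta_n\otimes s(\mu)\zeta$, for $\mu\in\mathcal H^{\otimes n}$, identifies $X_\sigma\otimes L_1$ with $\ell^2(\N)\otimes L_1$. Here $s(\xi)$ acts as $S\otimes s(\xi)$, with $S$ the unilateral shift, while $D$ and $G$ act on the second factor. Unit vectors almost fixed by $S$ show that $L_1$ is weakly contained in $X_\sigma\otimes L_1$. Hence $O\prec R$.

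Now apply Proposition \ref{prop:separation} to the unit of $\K(O^2)\prec\K(O^2,R)$, and then use the maps $R^l\to O$ above. We obtain $t_1,t_2\in O$ such that $t_i^*a\gamma^\sigma_g(t_j)$ is close to $\delta_{ij}a$ on any given compact subset of $O\times G$. By \eqref{eq:squares}, the algebra $(O_{\infty,G}\cap O')^G$ contains two isometries with orthogonal ranges, and hence a unital copy of $\Oi$. This implies equivariant $\Oi$-stability \cite[Corollary 3.8]{Sza18a}.

\smallskip
\emph{Step 2: necessity.}
The class of unitary representations $\rho$ with $\rho\otimes O\prec O$ is an invariant of cocycle conjugacy. It contains $\cF(\sigma)$, because $\cF(\sigma)\otimes O\sim\cF(\sigma)\otimes R\cong R\otimes_OR\sim O$. If $\rho$ belongs to it, then tensoring with $\iota_\sigma$ and $X_\sigma$ gives $\rho\subseteq\rho\otimes\cF(\sigma)\prec\cF(\sigma)$. So this class determines $\cF(\sigma)$ up to weak equivalence.

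\smallskip
\emph{Step 3: sufficiency.}
Suppose that $\cF(\sigma)\sim\cF(\tau)$. Put $E=X_\sigma\otimes\iota_\tau$ and $E'=X_\tau\otimes\iota_\sigma$. Then
\[
E\otimes E'=X_\sigma\otimes\cF(\tau)\otimes\iota_\sigma\sim X_\sigma\otimes\cF(\sigma)\otimes\iota_\sigma=R\otimes_OR\sim O,
\]
and symmetrically. So $\Phi=\I(E)$ is an isomorphism with inverse $\I(E')$.

Let $x_\sigma$ be Pimsner's cycle \cite[Section 4]{Pim97}. It is given by the projection of $X_\sigma$ onto the complement of the vacuum, which is regarded as the correspondence $X_\sigma\otimes\sigma$. This cycle lies over $\I(X_\sigma)$, since $X_\sigma\otimes\sigma\subseteq R\otimes_OX_\sigma\sim X_\sigma$. The product $[\iota_\tau]\otimes x_\tau$ is the sum of $[\mathbb C]$ and a degenerate cycle. Hence $z=x_\sigma\otimes[\iota_\tau]\in KK^G_\Phi(O_\sigma,O_\tau)$ preserves the class of the unit, and its product with $z'=x_\tau\otimes[\iota_\sigma]$ is $x_\sigma\otimes[\iota_\sigma]$.

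To see that this product is $[O]$, we use Pimsner's homotopy. It deforms the left action on $R$. For $0\leq t\leq\pi/2$, the generator $s(\xi)$ acts as before on tensors of positive length, and on the vacuum $\Omega$ by
\[
\Omega\otimes b\mapsto\cos t\ \xi\otimes b+\sin t\ \Omega\otimes s(\xi)b.
\]
This is an equivariant compact perturbation, and at $t=\pi/2$ the cycle is the sum of $O$ and a degenerate cycle. The deformed correspondences $R_t$ are unital and have the same underlying equivariant Hilbert module as $R$. Therefore $R_t\sim R\otimes_OR_t=R\otimes_OR\sim O$, so the homotopy lies over the identity. Thus $z\otimes z'=[O_\sigma]$, and by symmetry $z$ is invertible. Theorem \ref{thm:classification} completes the proof.
\end{proof}

For $G=\mathbb R$, the complete invariant in Theorem \ref{thm:quasifree} is the closed additive semigroup generated by the spectrum of $\sigma$. Every closed subsemigroup of $\mathbb R$ that contains $0$ occurs.

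\end{document}
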